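\documentclass{elsarticle}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newdefinition{rema}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}

\title{\textbf{On the continuation beyond blow-up for the semilinear heat equation}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider nonnegative solutions of $u_t=\Delta u+u^p$ with a Sobolev subcritical exponent $p\ge 2$, on a torus or, when $p$ is an integer, in the whole space. We first show that every nonconstant blow-up solution can be continued analytically around its blow-up time. We then prove that it returns to the real time axis as a smooth solution, which is nowhere real and exists for all later times. This continuation is the limit of the solutions with slightly complex initial data. Finally, we describe it near the blow-up points, and we deduce that a blow-up solution is determined by its final profile on an arbitrary open set.
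\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the problem
\begin{equation}\label{eq:main}
u_t=\Delta u+u^p\quad\text{in }\Omega\times(0,T),\qquad u(0)=u_0,
\end{equation}
where
\begin{equation}\label{eq:p}
p\ge 2,\qquad (n-2)p<n+2 .
\end{equation}
Two settings are treated together:
\begin{itemize}
\item[(P)] $\Omega$ is a flat torus of dimension $n$;
\item[(W)] $\Omega=\R^n$ and $p$ is an integer.
\end{itemize}
Functions on a torus are identified with periodic functions on $\R^n$. By reflection, (P) contains the Neumann problem on an interval or a box. Let $X$ be the space of continuous complex-valued functions on $\Omega$, tending to zero at infinity in case (W), with the supremum norm $\|\cdot\|$. Throughout the paper, $u_0\in X$ is \emph{nonnegative and nonconstant}, and the maximal existence time $T$ of $u$ is finite. We denote by $\cB$ the blow-up set, which consists of the points $x_0$ such that $u$ is unbounded in every neighborhood of $(x_0,T)$. The \emph{final profile} $u(x,T)=\lim_{t\to T}u(x,t)$ is defined for $x\notin\cB$.

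The behavior of $u$ before $T$ is well understood. Giga and Kohn \cite{GK87,GK89} (see also \cite{GMS}) proved that
\begin{equation}\label{eq:typeI}
\|u(t)\|^{p-1}\le \frac{A_0}{T-t},
\end{equation}
and that for $x_0\in\cB$, locally uniformly in $y$,
\begin{equation}\label{eq:limit}
\lim_{t\uparrow T}\,(T-t)^{\frac1{p-1}}u(x_0+y\sqrt{T-t},t)=\kappa:=(p-1)^{-\frac1{p-1}} .
\end{equation}
Vel\'azquez classified the possible profiles \cite{V93a}, and showed that $\cB$ has locally finite $(n-1)$-dimensional Hausdorff measure \cite{V93b}. Merle and Zaag \cite{MZ98} showed that $u$ follows the ordinary differential equation $u'=u^p$ wherever it is large. Nguyen \cite{N} extended \eqref{eq:typeI}, \eqref{eq:limit} and the classification to strongly perturbed nonlinearities. We refer to \cite{MZ22,MTZ,FII} for recent developments.

Much less is known after $T$. Baras and Cohen \cite{BC} (see also \cite{GV}) showed that subcritical blow-up is \emph{complete}: if the nonlinearity is truncated and the truncation is then removed, the approximate solutions tend to $+\infty$ everywhere after $T$. On the other hand, the function $\kappa(T-t)^{-1/(p-1)}$, which models $u$ by \eqref{eq:limit}, is easily continued by going around $T$ in the complex plane. This raises the following question: \emph{can $u$ itself be continued in this way, and is the result a smooth global solution?}

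The question goes back to Masuda \cite{Ma}. For $p=2$ and data close to a constant, he continued the solution to a complex region which meets the real axis again, and he showed that the continuations from above and from below agree only for constant data. On the basis of computations, Cho, Okamoto and Sh\=oji \cite{COS} conjectured that the singularities of nonconstant solutions are branch points. A branching singularity was established for one explicit datum, with computer assistance, in \cite{TLJO}. Solutions on the unstable manifold of an equilibrium are studied in \cite{St,FS}. Fasondini, King and Weideman \cite{FKW} described a complex continuation on the real time axis, numerically and by formal asymptotics. To our knowledge, there is no result for general data, even when $n=1$ and $p=2$.

We answer the question for all data. Let
\begin{equation}\label{eq:sector}
\alpha=\frac{\pi}{p-1},\qquad \Sigma=\{re^{i\theta}:\ r>0,\ 0<\theta<\alpha\}.
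\end{equation}
When $p$ is not an integer, $z^p$ denotes the principal branch.

\begin{theo}[\textbf{Continuation beyond blow-up}]\label{th:main}
Assume \eqref{eq:p} and either {\rm(P)} or {\rm(W)}. There exists $\rho>0$ such that the following holds.\\
$(i)$ The map $t\mapsto u(t)\in X$ extends holomorphically to the slit disc $\{|t-T|<\rho\}\setminus[T,T+\rho)$, where $\|u(t)\|^{p-1}\le C/|\im t|$.\\
$(ii)$ For $T<t<T+\rho$, the limit $u^+(t)=\lim_{\eta\downarrow0}u(t+i\eta)$ exists in $X$. It continues as a classical solution for all $t>T$. If we set $u^+=u$ for $t\le T$, then $u^+$ is a classical solution of the equation in
\[
\big(\Omega\times(0,\infty)\big)\setminus\big(\cB\times\{T\}\big).
\]
$(iii)$ We have $\im u^+(x,t)>0$ for all $x\in\Omega$ and $t>T$. Hence the continuation through the lower half-plane, which is $\overline{u^+}$, differs from $u^+$ at every such point.
\end{theo}

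\noindent The function $u^+$ can also be obtained without leaving real time.

\begin{theo}[\textbf{$u^+$ as a limit of global solutions}]\label{th:stab}
Let $v_0\in X$ take values in $\overline\Sigma$, with $\im v_0\not\equiv0$ (for instance $v_0=e^{i\varepsilon}u_0$). Then the solution $v$ with initial datum $v_0$ is global. As $\|v_0-u_0\|\to0$, we have $v(t)\to u^+(t)$ in $X$, uniformly on compact subsets of $[0,T)\cup(T,\infty)$.
\end{theo}

\noindent The next result is the counterpart of \eqref{eq:limit} on the other side of $T$.

\begin{theo}[\textbf{Behavior just after blow-up}]\label{th:after}
For every $x_0\in\cB$, locally uniformly in $y$,
\[
\lim_{t\downarrow T}\,(t-T)^{\frac1{p-1}}u^+(x_0+y\sqrt{t-T},t)=\kappa e^{i\alpha}.
\]
\end{theo}

\noindent Finally, the continuation gives two statements in which only real solutions appear.

\begin{theo}[\textbf{Rigidity of blow-up solutions}]\label{th:real}
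$(i)$ Let $t_*<T$ be close to $T$. For \emph{every} $x\in\Omega$, the Taylor series of $u(x,\cdot)$ at $t_*$ has radius of convergence exactly $T-t_*$.\\
$(ii)$ Let $\tilde u$ be a second solution satisfying our assumptions, with blow-up time $\tilde T$. Suppose that $u(\cdot,T)=\tilde u(\cdot,\tilde T)$ on a nonempty open set disjoint from both blow-up sets. Then $u(T-s)=\tilde u(\tilde T-s)$ for $0<s\le\min\{T,\tilde T\}$.
\end{theo}

\begin{rema}
No assumption is made on the profile, on the shape of $\cB$, or on the monotonicity of $u$. Constant data must be excluded, since for $p=2$ the solution $1/(T-t)$ stays real after $T$.
\end{rema}

\begin{rema}
Subcriticality is used only through \eqref{eq:typeI}, \eqref{eq:limit}, estimate \eqref{eq:ode} below and the fact that $\cB\ne\Omega$. The theorems therefore hold in any dimension for solutions with these properties. The condition $p\ge2$ means that $\Sigma$ is convex. We do not treat $1<p<2$, nor the perturbed nonlinearities of \cite{N}.
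\end{rema}

\begin{rema}
In case (W), if the open set in Theorem \ref{th:real}$(ii)$ is connected to infinity outside the blow-up sets, the conclusion can also be reached by backward uniqueness in unbounded domains \cite{ESS}. That argument is not available on a torus, or inside a closed blow-up hypersurface.
\end{rema}

\begin{rema}
The proof cannot be a perturbation of the ordinary differential equation, because the solution of that equation starting from $u(x,t_*)$ has a real singularity after $T$ for every $x$ near $\cB$. Diffusion has to remove all these singularities. We use three arguments.\\
- Near $\cB$, we show that $u(x,\cdot)$ maps the upper half of a disc into $\Sigma$, so that $u$ and $u^{p-1}$ are Pick functions of time (Proposition \ref{pr:tri}).\\
- The Taylor coefficients of $u$ in time are then almost positive and satisfy an elliptic inequality. This carries the singularity at $T$ to regular points and forces $u^+$ to be non-real (Proposition \ref{pr:nonreal}).\\
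- The logarithmic estimate of Moser \cite{Mo} spreads the positivity of $\im u$. The potential in this estimate is unbounded, but its time averages are controlled by holomorphy (Proposition \ref{pr:bound}).
\end{rema}

The paper is organized as follows. Section \ref{sec:complex} collects facts on complex-valued solutions. In Section \ref{sec:ext} we extend $u$ to complex times. In Section \ref{sec:return} we return to the real axis and prove Theorems \ref{th:main} and \ref{th:stab}. Section \ref{sec:cons} contains the proofs of Theorems \ref{th:after} and \ref{th:real}. Auxiliary results are proved in the appendices.

\section{Complex-valued solutions}\label{sec:complex}

\subsection{Local theory}

If $p$ is an integer, let $\cO=\mathbb C$. Otherwise $\alpha<\pi$; we then fix $\beta\in(\max\{\alpha,\frac\pi2\},\pi)$ and let $\cO=\{z\ne0:|\arg z|<\beta\}$. In both cases $z^p$ is holomorphic in $\cO$ and Lipschitz on bounded subsets of $\overline\cO$. Moreover $|\im z^p|\le C|z|^{p-1}|\im z|$ on $\overline\cO$.

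For $|\vartheta|\le\pi/3$ and $s>0$, the formula for the heat kernel gives
\begin{equation}\label{eq:kernel}
\big|e^{se^{i\vartheta}\Delta}\phi\big|\le C_0\,e^{sD\Delta}|\phi|,\qquad D=\frac1{\cos\vartheta}\in[1,2],\quad C_0=2^{n/2}.
\end{equation}
By standard semigroup theory \cite{He}, the equation can be solved in $X$ along any segment $t=t_0+se^{i\vartheta}$, starting from a datum with values in $\cO$. The solution depends continuously on the datum, and it is holomorphic in $t$ near each point of the segment other than $t_0$. It continues as long as its values remain in a compact subset of $\cO$.

Suppose that $v$ is a holomorphic solution near a vertical segment $\{t_0+i\eta\}$. Solving the equation along the horizontal lines $t=t_0+i\eta+s$ then gives a holomorphic extension of $v$, because $\partial_\eta v$ and $i\partial_sv$ solve the same linear problem. On a horizontal line, $b=\im v$ satisfies
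\begin{equation}\label{eq:b}
b_s=\Delta b+Vb,\qquad V=\frac{\im v^p}{\im v},\qquad |V|\le C|v|^{p-1}.
\end{equation}

\subsection{Two convex functions}

For $z=re^{i\theta}\in\Sigma$, we define
\begin{equation}\label{eq:NY}
N(z)=\frac{r}{(\sin(p-1)\theta)^{1/(p-1)}},\qquad Y(z)=\frac{r}{\sin\theta}=\frac{|z|^2}{\im z}.
\end{equation}
Both functions are at least $|z|$. Since $\sin(p-1)\theta\ge\sin\theta$ for $0<\theta\le\alpha/2$, we have
\begin{equation}\label{eq:Nlow}
N(z)^{p-1}\le \frac{|z|^p}{\im z}\qquad\text{if }0<\arg z\le\frac\alpha2 .
\end{equation}

\begin{lemm}[\textbf{Subsolutions of the heat equation}]\label{le:convex}
Let $v$ be a solution on a horizontal line. On any open set where $v\in\Sigma$, the functions $N(v)$ and $Y(v)$ are subsolutions of the heat equation, and
\begin{equation}\label{eq:V}
V\ge p\re\big(v^{p-1}\big).
\end{equation}
\end{lemm}

\begin{proof}
A function $r\Phi(\theta)$ is convex when $\Phi''+\Phi\ge0$. For $\Phi=(\sin k\theta)^{-1/k}$ we find $\Phi''+\Phi=(k+1)\Phi/\sin^2k\theta$. Thus $N$ is convex in $\Sigma$, and $Y$ is convex in the upper half-plane. It is therefore enough to check that they do not increase along $\dot z=z^p$.

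The quantity $N^{1-p}=\im(-z^{1-p})$ is constant along this flow. For $Y$, we have
\begin{equation}\label{eq:Ydot}
\frac{\dot Y}{Y}=2\re z^{p-1}-\frac{\im z^p}{\im z}=-r^{p-1}\frac{\sin(p-2)\theta}{\sin\theta}\le0 .
\end{equation}
Finally,
\[
\frac{\sin p\theta}{\sin\theta}-p\cos(p-1)\theta=\big(\cot\theta-(p-1)\cot(p-1)\theta\big)\sin(p-1)\theta .
\]
This is nonnegative because $s\cot s$ decreases on $(0,\pi)$, which proves \eqref{eq:V}.
\end{proof}

The next result is close to a theorem of Guo, Ninomiya, Shimojo and Yanagida \cite{GNSY}, who proved global existence for $p=2$ when $\re v_0<C\im v_0$.

\begin{prop}[\textbf{Global existence in the sector}]\label{pr:global}
Let $v_0\in X$ take values in $\overline\Sigma$, with $\im v_0\not\equiv0$. Then the solution $v$ is global in real time, takes values in $\overline\Sigma$, and $\im v>0$ for $t>0$.
\end{prop}

\begin{proof}
The set $\overline\Sigma$ is convex and the vector field $z^p$ is tangent to its boundary, so it is invariant \cite{We}. By \eqref{eq:b} and the strong maximum principle, $b=\im v>0$ for $t>0$. Fix a small $t_0>0$. In case (P), we get $|v|\le Y(v)\le\max Y(v(t_0))$ for $t\ge t_0$, since \eqref{eq:Ydot} also holds for $\theta=\alpha$ when $\alpha<\pi$. Hence $v$ is global.

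In case (W), fix $t_2>t_0$. Let $U$ be the real solution with $U(t_0)=\chi\re v(t_0)$, where the cut-off $\chi$ vanishes on a large ball and equals $1$ near infinity. If the ball is large enough, $U$ is small and exists on $[t_0,t_2]$. The function $Z=Y(v-U)=|v-U|^2/b$ is bounded at $t_0$. Along the ordinary differential equation,
\[
\frac{\dot Z}{Z}=2\re\frac{v^p-U^p}{v-U}-\frac{\im v^p}{\im v}.
\]
This equals $2U$ if $p=2$. If $p\ge3$, then by \eqref{eq:Ydot} it is at most
\[
-c|v|^{p-1}+C|U|(|v|+|U|)^{p-2}\le C|U|^{p-1}.
\]
By convexity, $Z_t\le\Delta Z+CZ$. On compact subintervals of positive times, \eqref{eq:b} gives $b\ge ce^{-C|x|^2}$, so the maximum principle applies to $Z$. Hence $|v-U|\le Z$ stays bounded up to $t_2$, which is arbitrary.
\end{proof}

\section{Extension to complex times}\label{sec:ext}

We first fix some notation. We then extend $u$ to a short vertical segment, and finally to a triangle whose base contains $T$.

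\subsection{The real solution near its blow-up time}

We use the following estimate of Merle and Zaag \cite{MZ98}. Its proof for our class of data is recalled in Appendix A:
\begin{equation}\label{eq:ode}
|u_t-u^p|\le\tfrac14u^p+C_*\qquad\text{in }\Omega\times[T/2,T).
\end{equation}
Fix $K\ge1$ with $K^p\ge4C_*$, so that $u_t\ge\frac12u^p$ wherever $u\ge K$. In case (W), the upper bound in \eqref{eq:ode} shows that $u$ is bounded for large $|x|$ up to $T$. So in both cases $\cB$ is compact and nonempty, and $\cB\neq\Omega$ by \cite{V93b}.

For a small $d>0$, let
\[
\omega_j=\{x\in\Omega:\ \operatorname{dist}(x,\cB)<jd\},\qquad j=1,2,3,4 .
\]
By \eqref{eq:limit}, $u$ exceeds $K$ near each point of $\cB$ at some time close to $T$, and it then stays above $K$. Thus, for every small $d$, we have $\overline{\omega_4}\ne\Omega$ and there is $L\ge1$ such that
\begin{equation}\label{eq:KL}
u\ge K\ \text{ in }\omega_4\times[T-d,T),\qquad u\le L\ \text{ in }(\Omega\setminus\omega_1)\times[T/2,T).
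\end{equation}
In case (P), $u$ also has a positive lower bound for $t\ge T/2$.

Below, $\delta\in(0,d)$ is a small parameter which is chosen last, and the constants do not depend on it unless this is stated. We write $t_1=T-\delta$ and $u_1=u(\cdot,t_1)$.

\begin{lemm}[\textbf{The initial segment}]\label{le:seg}
There are $\sigma\in(0,1)$ and $C_1>0$ such that, for small $\delta$, $u$ is holomorphic near the segment $\Gamma=t_1+i[0,2\sigma\delta]$. For $t\in\Gamma$, we have
\[
\re u_t\ge\tfrac14u_1^p,\quad |u-u_1|\le\tfrac12\sin(\tfrac\alpha2)\,u_1\ \text{ in }\omega_4,\qquad |u_t|\le C_1-1\ \text{ in }\Omega\setminus\omega_1 .
\]
\end{lemm}

\begin{proof}
By \eqref{eq:ode}, $u_t\ge-C_*$ and $pu^{p-1}u_t\ge-C'$ for some $C'>0$. Hence $\psi=u_t+2C_*+C't$ is a supersolution of the heat equation, and $|u_t|\le\psi\le C(u^p+1)$. By \eqref{eq:ode} and \eqref{eq:typeI}, $|\partial_t\log(u+1)|\le C/\delta$ on $[T-2\delta,T-\delta/2]$. So on this interval $u+1$ is comparable to $u_1+1$, and $\psi\le C(u_1^p+1)$.

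Let $h=c\delta$ with $c\le1/8$, and let $t'=t_1-h$. We solve the equation along the segments $t=t'+se^{i\vartheta}$, where $0\le s\le2h$ and $|\vartheta|\le\pi/3$. As long as $\|u\|\le2(A_0/\delta)^{1/(p-1)}$, the function $u_t$ solves a linear equation with a potential bounded by $C/\delta$. Then \eqref{eq:kernel} and Gronwall's lemma give
\begin{equation}\label{eq:ut}
|u_t(t)|\le Ce^{sD\Delta}\psi(t')\le C\psi(t'+sD)\le C(u_1^p+1),
\end{equation}
with $C$ independent of $c$. Therefore $|u(t)-u(t')|\le Cc\,u(t')+C\delta$, and we fix $c$ with $Cc\le1/4$. For small $\delta$, this improves the assumed bound on $\|u\|$. In case (P), it also keeps $\re u$ bounded below by a positive constant.

So $u$ extends to the whole sector, which contains the disc $|t-t_1|\le h/2$. By \eqref{eq:ut} and Cauchy's estimate, $|u_{tt}|\le C(u_1^p+1)/\delta$ for $|t-t_1|\le h/4$. On $\Gamma$ we obtain
\[
|u_t(t)-u_t(t_1)|\le C\sigma(u_1^p+1),\qquad |u(t)-u_1|\le C\sigma\delta(u_1^p+1).
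\]
In $\omega_4$ we have $u_1\ge1$, $u_t(t_1)\ge\frac12u_1^p$ and $\delta u_1^{p-1}\le A_0$. The first two claims follow for small $\sigma$. The third follows from \eqref{eq:ut} and \eqref{eq:KL}.
\end{proof}

\subsection{Extension to a triangle}

We call a solution $v$ \emph{admissible} if it is holomorphic near $\Gamma$ and
\[
\im v(t_1)\ge0,\qquad \|v-u\|+\|v_t-u_t\|\le\delta\ \text{ on }\Gamma .
\]
In particular, $u$ itself is admissible. Let
\[
\cT=\{t:\ \re t\ge t_1,\ \ 0<\im t\le\sigma(T+\delta-\re t)\}.
\]
Every point of $\cT$ is joined to $\Gamma$ inside $\cT$ both by a horizontal segment and by a segment of slope $-\sigma$.

\begin{prop}[\textbf{Holomorphic extension}]\label{pr:tri}
Let $M=C_0(L+1)+2$ and $A=16M^p$. If $\delta$ is small enough, every admissible solution $v$ extends holomorphically to $\cT$, and for $t\in\cT$:\\
$(a)$ $|v|\le M$ in $\Omega\setminus\omega_2$;\\
$(b)$ $v\in\Sigma$ and $|v|^{p-1}\le A/\im t$ in $\omega_3$;\\
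$(c)$ $\im v\ge-C\im t$ in $\Omega$.
\end{prop}

\begin{proof}
Since $\partial_\eta\im v=\re v_t$, Lemma \ref{le:seg} gives, at $t=t_1+i\eta\in\Gamma$ and for small $\delta$,
\begin{equation}\label{eq:init}
\begin{gathered}
\im v\ge\tfrac18\eta u_1^p,\quad |v|\le2u_1,\quad|\arg v|\le\tfrac\alpha2\qquad\text{in }\omega_4,\\
\im v\ge-C_1\eta,\quad|v-u_1|\le C\delta\qquad\text{in }\Omega\setminus\omega_1 .
\end{gathered}
\end{equation}
Fix $\eta_*>0$, and let $\cT_\lambda=\{t\in\cT:\im t\ge\eta_*,\ \re t\le\lambda\}$. We argue by continuity in $\lambda\ge t_1$. Assume that $v$ exists on $\cT_\lambda$ and satisfies $(a)$ there. We will prove $(b)$ and $(c)$, show that the values of $v$ lie in a compact subset of $\cO$ which is independent of $\lambda$, and improve $M$ to $M-1$ in $(a)$. The smallness required of $\delta$ will not depend on $\lambda$ or $\eta_*$, so this proves the proposition.

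In Steps 1 and 2, we work on a line $t=t_1+i\eta+s$, with $0\le s\le2\delta$.

\medskip\noindent\emph{Step 1: the imaginary part.} Fix a smooth function $\chi\le1/8$ which vanishes on $\overline{\omega_2}$, equals $1/8$ near $\partial\omega_3$, and equals $-C_1$ outside $\omega_4$. Let $\zeta=\chi-C_2s$. Outside $\omega_2$, we have $|V|\le CM^{p-1}$. Hence we can fix $C_2$ so large that, whenever $2C_2\delta\le1/16$, $\zeta$ is a subsolution of \eqref{eq:b} in $\Omega\setminus\omega_2$. Define
\[
\underline b=\eta\max\{\zeta,0\}\ \text{ in }\omega_3,\qquad \underline b=\eta\zeta\ \text{ in }\Omega\setminus\omega_3 .
\]
We have $\zeta\ge1/16$ near $\partial\omega_3$, and $\zeta<0$ on $\overline{\omega_2}$ for $s>0$. So $\underline b$ is a weak subsolution of \eqref{eq:b} in all of $\Omega$, whatever the size of $V$ in $\omega_2$. By \eqref{eq:init} and comparison, $\im v\ge\underline b$. This proves $(c)$, and shows that
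\begin{equation}\label{eq:bdry}
\im v\ge\eta/16\qquad\text{on }\partial\omega_3 .
\end{equation}
Together with \eqref{eq:init} and \eqref{eq:b}, this gives $\im v>0$ on $\overline{\omega_3}$.

\medskip\noindent\emph{Step 2: the bound near $\cB$.} Let $x_0\notin\omega_3$. In the ball $B_d(x_0)$, we have $|v|\le M$ and $|v_s-\Delta v|\le M^p$. By \eqref{eq:KL} and interior estimates, $u_1$ is Lipschitz in this ball, uniformly in $\delta$. Given $\varepsilon>0$, we compare the real and imaginary parts of $v-u_1(x_0)$ with
\[
\pm\big(C\delta+\varepsilon+C_\varepsilon(|x-x_0|^2+2ns)+M^ps\big).
\]
We obtain
\begin{equation}\label{eq:close}
\sup_{\Omega\setminus\omega_3}|v-u_1|\to0\quad\text{as }\delta\to0,\ \text{ uniformly on }\cT_\lambda .
\end{equation}
In particular, $0<\arg v\le\alpha/2$ on $\partial\omega_3$ for small $\delta$. By \eqref{eq:Nlow}, \eqref{eq:init} and \eqref{eq:bdry}, we have $N(v)^{p-1}\le A/\eta$ on the parabolic boundary of $\omega_3\times\{s>0\}$.

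By Lemma \ref{le:convex}, this bound holds in $\omega_3$ as long as $v\in\Sigma$. The closure of the set $\{N^{p-1}\le A/\eta\}$ meets $\partial\Sigma$ only at $0$, while $\im v>0$. So $v$ never leaves $\Sigma$, and $(b)$ follows.

Now $|V|\le C/\eta_*$ in $\omega_3$, so $\im v$ is bounded below there by a positive constant depending on $\eta_*$. With \eqref{eq:close}, this confines the values of $v$ to a fixed compact subset of $\cO$.

\medskip\noindent\emph{Step 3: the bound away from $\cB$.} Join $\Gamma$ to a given point of $\cT_\lambda$ by the segment of slope $-\sigma$, which lies in $\cT_\lambda$. Its length is $S\le3\delta$. At arclength $s$ we have $\im t\ge\sigma(S-s)/2$. By $(a)$ and $(b)$, for small $\delta$,
\[
\|v\|^{p-1}\le\frac{2A}{\sigma(S-s)} .
\]
For $x_0\notin\omega_2$, the initial value of $v$ on this segment is bounded by $L+1$ in $B_d(x_0)$, by \eqref{eq:init}. Lemma \ref{le:local} in Appendix A then gives $|v(x_0,t)|\le C_0(L+1)+1=M-1$, provided that $\delta$ is small.
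\end{proof}

\section{Return to the real axis}\label{sec:return}

From now on $\delta$ is fixed, and constants may depend on it. Let $\rho=\sigma\delta/8$ and
\[
D^+=\{|t-T|<4\rho,\ \im t>0\}\subset\cT .
\]
We apply Proposition \ref{pr:tri} to $u$. By continuous dependence, the extension tends to the real solution as $\im t\to0$ with $\re t<T$. Reflection then gives Theorem \ref{th:main}$(i)$, in the slit disc of radius $4\rho$.

By $(a)$ and interior estimates on horizontal lines, $u_t$ is bounded on $D^+$, locally uniformly in $\Omega\setminus\overline{\omega_2}$. Since $\partial_\eta u=iu_t$, the limit
\[
u^+(x,t)=\lim_{\eta\downarrow0}u(x,t+i\eta)
\]
exists locally uniformly for $x\notin\overline{\omega_2}$ and $|t-T|<4\rho$. It is a classical solution there, and $\im u^+\ge0$ by $(c)$. The behavior in $\omega_2$ is the object of the next two propositions.

\begin{prop}[\textbf{The continuation is not real}]\label{pr:nonreal}
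Let $\omega$ be a connected component of $\omega_3$, and let $0<\tau<\rho$. Then $\im u^+>0$ at some point of $(\omega\setminus\overline{\omega_2})\times(T,T+\tau)$.
\end{prop}

\begin{prop}[\textbf{Uniform bound up to the real axis}]\label{pr:bound}
For each $\tau\in(0,\rho)$, the norm $\|u(t+i\eta)\|$ is bounded for $t\in[T+\tau,T+\rho]$ and $\eta\in(0,\rho)$.
\end{prop}

\noindent We postpone their proofs and first deduce the main results.

\begin{proof}[\textbf{Proof of Theorems \ref{th:main} and \ref{th:stab} admitting Propositions \ref{pr:nonreal} and \ref{pr:bound}}]
By Proposition \ref{pr:bound} and parabolic estimates, $\|u_t(t+i\eta)\|$ is bounded as $\eta\to0$, locally uniformly for $t\in(T,T+\rho)$. Hence $u^+(t)$ exists in $X$ for these times, and it is a classical solution. We have $\im u^+\ge0$ by $(c)$. Proposition \ref{pr:nonreal}, \eqref{eq:b} and the strong maximum principle then give $\im u^+>0$ in $\Omega\times(T,T+\rho)$. In particular, $u^+$ takes values in $\cO$.

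Let $v_0$ be as in Theorem \ref{th:stab}. By Proposition \ref{pr:global}, $v$ is global and $\im v(t_1)\ge0$. We use continuous dependence along the real axis and along the segments in the proof of Lemma \ref{le:seg}, together with Cauchy's estimate. This shows that $v\to u$ and $v_t\to u_t$ on $\Gamma$ as $v_0\to u_0$. So $v$ is eventually admissible, and extends to $\cT$. Since $v$ is global in real time, this extension is continuous up to the base of $\cT$, where it equals the real-time solution.

Fix $t_2\in(T,T+\rho)$, and consider the segment of slope $-\sigma$ from $\Gamma$ to $t_2$. Both $u$ and $v$ solve the equation along it, and $u$ is continuous in $X$ up to the endpoint. Continuous dependence along this segment gives $v(t_2)\to u^+(t_2)$.

It follows that $u^+(t_2)$ takes values in $\overline\Sigma$. By Proposition \ref{pr:global}, $u^+$ is global and $\im u^+>0$ for all $t>T$. Continuous dependence on $[0,T)$ and on $[t_2,\infty)$ now proves Theorem \ref{th:stab}.

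It remains to consider $t=T$. We have seen that $u^+$ is a classical solution across this time outside $\overline{\omega_2}$. The number $d$ can be taken arbitrarily small, and the analytic continuation does not depend on it. So the same holds outside $\cB$.
\end{proof}

\subsection{The continuation is not real}

\begin{proof}[\textbf{Proof of Proposition \ref{pr:nonreal}}]
The component $\omega$ contains a point $x_0\in\cB$. Since $\omega_3\ne\Omega$, it also contains a ball $B'$ disjoint from $\overline{\omega_2}$. Assume by contradiction that $\im u^+=0$ in $B'\times(T,T+\tau)$.

\medskip\noindent\emph{Step 1: Taylor coefficients.} For $x\in\omega$, statement $(b)$ shows that $u(x,\cdot)$ and $u(x,\cdot)^{p-1}$ have positive imaginary parts in $D^+$, and are bounded by $C/\im t$. By Lemma \ref{le:pick}$(ii)$ in Appendix B, there are positive measures $\mu_x$, $\nu_x$ on $[T,T+3\rho]$ such that
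\begin{equation}\label{eq:rep}
u(x,t)=\int\frac{d\mu_x(\xi)}{\xi-t}+H_x(t),\qquad u(x,t)^{p-1}=\int\frac{d\nu_x(\xi)}{\xi-t}+\tilde H_x(t).
\end{equation}
The masses of these measures are bounded uniformly in $x$. The functions $H_x$, $\tilde H_x$ are holomorphic and uniformly bounded for $|t-T|\le2\rho$.

Let $0<R\le\rho/4$. Denote by $c_k(x)$ and $g_k(x)$ the Taylor coefficients of $u$ and $u^{p-1}$ at $t=T-R$, and set
\[
m_k=\int\frac{d\mu_x(\xi)}{(\xi-T+R)^{k+1}},\qquad l_k=\int\frac{d\nu_x(\xi)}{(\xi-T+R)^{k+1}} .
\]
With $C$ independent of $x$, $k$ and $R$, we have
\begin{equation}\label{eq:coef}
|c_k-m_k|+|g_k-l_k|\le C\rho^{-k},\qquad c_0\ge1,\qquad m_{k+1}\le m_k/R .
\end{equation}
Splitting the integral at $\xi=T+R$, we also get, for $0\le j\le k$,
\begin{equation}\label{eq:mom}
m_{k-j}\le(2R)^jm_k+C(2R)^{j-k-1},
\end{equation}
and the same inequality holds for $l_{k-j}$.

\medskip\noindent\emph{Step 2: an elliptic inequality.} The equation for $u$ gives
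\[
\Delta c_k=(k+1)c_{k+1}-\sum_{j=0}^kc_jl_{k-j}-\sum_{j=0}^kc_j(g_{k-j}-l_{k-j}).
\]
Since $c_0\ge1$ and $c_j\ge-C\rho^{-j}$, inequality \eqref{eq:mom} yields
\[
\sum_{j=0}^kc_jl_{k-j}\ge l_k\Big(1-C\sum_{j\ge1}(2R/\rho)^j\Big)-C(2R)^{-k-1}.
\]
We fix $R$ so small that the factor multiplying $l_k$ is nonnegative. Constants may now depend on $R$. By \eqref{eq:coef} and \eqref{eq:mom},
\[
\sum_{j=0}^k|c_j||g_{k-j}-l_{k-j}|\le C\sum_{j=0}^k m_{k-j}\rho^{-j}+C(k+1)\rho^{-k}\le Cm_k+C(2R)^{-k}.
\]
Thus $\Delta c_k\le C(k+1)\big(m_k+(2R)^{-k}\big)$. Choose $C'$ so that
\[
\phi_k:=c_k+C'(2R)^{-k}\ge m_k+(2R)^{-k}.
\]
Then
\begin{equation}\label{eq:ell}
\phi_k>0,\qquad \Delta\phi_k\le C(k+1)\phi_k\qquad\text{in }\omega .
\end{equation}

\medskip\noindent\emph{Step 3: conclusion.} We may assume that $\tau\le R$. For $x\in B'$, the function $u(x,\cdot)$ is continuous up to the real axis, and real on $(T-4\rho,T+\tau)$. So $\mu_x$ vanishes on $[T,T+\tau)$, and $\phi_k\le C(R+\tau)^{-k}$ in $B'$.

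Suppose that $\phi\ge0$ and $\Delta\phi\le\lambda^2\phi$ in a ball $B_r(x)$. Comparing its spherical means with those of $e^{\lambda x_1}$, we see that the average of $\phi$ over the ball is at most $e^{\lambda r}\phi(x)$. We apply this to \eqref{eq:ell} along a fixed finite chain of balls in $\omega$, which joins $B'$ to a ball $B$ centered at $x_0$. We obtain
\[
\int_B\phi_k\,dx\le Ce^{C\sqrt k}(R+\tau)^{-k}.
\]
Hence, for almost every $x\in B$, the series $\sum_k(R+\tau/2)^km_k(x)$ converges. This forces $\mu_x([T,T+\tau/2])=0$. For such $x$, \eqref{eq:rep} gives $u(x,t)\le C/\tau+C$ for $T-\rho<t<T$, with a constant independent of $x$. By continuity, $u$ is bounded in $B\times(T-\rho,T)$. This contradicts $x_0\in\cB$.
\end{proof}

\subsection{Boundedness up to the real axis}

\begin{proof}[\textbf{Proof of Proposition \ref{pr:bound}}]
In view of $(a)$, $(b)$ and compactness, it is enough to bound $u(x,t+i\eta)$ for small $\eta$ and for $(x,t)$ near a given point $(x_0,t_2)\in\overline{\omega_2}\times(T,T+\rho]$. We regard
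\[
b=\im u(x,t+i\eta),\qquad g=u(x,t+i\eta)^{p-1},\qquad Y=Y(u(x,t+i\eta))
\]
as functions of real $(x,t)$. All constants below are independent of $\eta$.

Let $\omega$ be the component of $\omega_3$ which contains $x_0$. By Proposition \ref{pr:nonreal}, there is $(x',t')\in\omega\times(T,t_2)$ such that $b\ge c>0$ in a fixed neighborhood of $(x',t')$, for small $\eta$. Fix $\varphi\in C_c^\infty(B_2\times(-2,2))$ with $\iint\varphi^2=1$ and $\varphi>0$ on $\overline{B_1}\times[-1,1]$. Define
\[
J(x,t,r)=\iint\varphi^2(y,s)\,\ell(y,s)\,dy\,ds,\qquad \ell(y,s)=\log b(x+ry,t+r^2s).
\]

\medskip\noindent\emph{Step 1: a lower bound for $J$.} By \eqref{eq:b} and \eqref{eq:V},
\[
\ell_s\ge\Delta\ell+|\nabla\ell|^2+p\,r^2\re g .
\]
Let $(x,t,r)$ move along a smooth path with parameter $\lambda$, and set
\[
\xi=\frac{\dot x+\dot ry}{r},\qquad\Theta=\frac{\dot t+2r\dot rs}{r^2}.
\]
Then $\dot J=\iint\varphi^2(\xi\cdot\nabla\ell+\Theta\ell_s)$. Suppose that $\Theta>0$ for $|s|\le2$. We integrate by parts in $y$ and complete the square, to get
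\[
\dot J\ge-\iint\frac{|\varphi\xi-2\Theta\nabla\varphi|^2}{4\Theta}+p\re\iint\varphi^2\Theta\,r^2g .
\]
The function $g$ is holomorphic in time and bounded by $A/\im t$. By Lemma \ref{le:pick}$(i)$ with $h=r^2$, the last integral is bounded by $C\max_{|s|\le2}\Theta$. Therefore $\dot J\ge-C$ along any path on which $|\xi|$, $\Theta$ and $1/\Theta$ are bounded.

Fix a small $r_0>0$, so that $J(x',t',r_0)\ge\log c$. Let $(x,t)$ be close to $(x_0,t_2)$, and let $0<r\le r_0$. We use two paths in succession.
\begin{itemize}
\item[-] With the radius fixed at $r_0$, we go from $(x',t')$ to $(x,\,t+3r^2-3r_0^2)$. The space variable follows a curve in $\omega$, and time increases linearly.
\item[-] With $x$ fixed, we take $r(\lambda)=r_0e^{-\lambda}$ and $t(\lambda)=t+3r^2-3r(\lambda)^2$, for $0\le\lambda\le\log(r_0/r)$. Here $\xi=-y$ and $\Theta=6-2s\in[2,10]$.
\end{itemize}
This yields
\begin{equation}\label{eq:J}
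J(x,t,r)\ge-C\log(1/r).
\end{equation}

\medskip\noindent\emph{Step 2: $Y$ is polynomially bounded on most of each cylinder.} The function $g^{1/2}$ is holomorphic in time, is bounded by $C/\im t$, and takes values in the first quadrant. Hence Lemma \ref{le:pick}$(i)$ gives
\[
\iint\varphi^2|g|^{1/2}\le\sqrt2\,\Big|\iint\varphi^2g^{1/2}\Big|\le Cr^{-2}.
\]
By Jensen's inequality, $\iint\varphi^2\log_+|u|\le C\log(1/r)$. Since $b\le|u|$, we have $\log_+Y\le3\log_+|u|-\log b$. Let $Q_r=B_r(x)\times(t-r^2,t]$. Using \eqref{eq:J}, we find
\[
\frac1{|Q_r|}\iint_{Q_r}\log_+Y\le C\log(1/r).
\]
So, for every $m>0$,
\begin{equation}\label{eq:meas}
|\{Y>r^{-m}\}\cap Q_r|\le\frac Cm|Q_r| .
\end{equation}

\medskip\noindent\emph{Step 3: iteration.} By Lemma \ref{le:convex}, $(Y-r^{-m})_+$ is a subsolution of the heat equation. The local maximum estimate and \eqref{eq:meas} give, for $m$ large and fixed,
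\[
Y(x,t)\le r^{-m}+\frac C{|Q_r|}\iint_{Q_r}(Y-r^{-m})_+\le r^{-m}+\frac12\sup_{Q_r}Y .
\]
We apply this successively with the radii $r_j=r_*j^{-2}$, $j\ge1$. If $r_*$ is small, all the cylinders involved stay in the neighborhood of $(x_0,t_2)$ where \eqref{eq:J} holds. For each fixed $\eta$, the function $Y$ is bounded in that neighborhood, so the remainder in the iteration tends to zero. Consequently, near $(x_0,t_2)$,
\[
|u|\le Y\le\sum_{j\ge1}2^{1-j}r_j^{-m}<\infty ,
\]
uniformly in $\eta$.
\end{proof}

\section{Consequences of the continuation}\label{sec:cons}

\begin{proof}[\textbf{Proof of Theorem \ref{th:after}}]
For $\lambda>0$, let
\[
w_\lambda(x,t)=\lambda^{\frac1{p-1}}u(x_0+\sqrt\lambda\,x,\,T+\lambda t).
\]
This solution is holomorphic in a slit disc of radius $4\rho/\lambda$, and $|w_\lambda|^{p-1}\le C/|\im t|$. By Lemma \ref{le:pick}$(iii)$, it is locally bounded in $\mathbb C\setminus[0,\infty)$, uniformly in $x$ and $\lambda$. By \eqref{eq:limit} and Vitali's theorem, as $\lambda\to0$,
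\begin{equation}\label{eq:vitali}
w_\lambda(x,t)\to\kappa(-t)^{-\frac1{p-1}}\quad\text{locally uniformly in }\R^n\times(\mathbb C\setminus[0,\infty)).
\end{equation}

Let $\frac12\le\re t\le2$ and $0<\im t\le\frac14$. Consider the segment with direction $e^{-i\pi/4}$ and a small fixed length $S\le\frac14$ which ends at $t$. By \eqref{eq:vitali}, at its initial point we have $|w_\lambda|\le4\kappa+1$ on any given ball, for small $\lambda$. Lemma \ref{le:local} shows that $w_\lambda(x,t)$ is bounded for such $t$, locally uniformly in $x$.

Interior estimates on horizontal lines then bound $\partial_tw_\lambda(x,1+i\eta)$ for $0<\eta\le\frac14$. So \eqref{eq:vitali} extends to $t=1+i0$, where the limit equals $\kappa e^{i\alpha}$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{th:real}}]
$(i)$ For $T-\rho<t_*<T$, the disc $|t-t_*|<T-t_*$ lies in the slit disc of radius $4\rho$. So the radius of convergence is at least $T-t_*$. If it were larger, the sum of the series would equal $u^+(x,t)$ for real $t$ slightly larger than $T$. This sum is real, which contradicts Theorem \ref{th:main}$(iii)$.

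$(ii)$ After a translation in time, we may assume that $\tilde T=T$. Let $B_{2r}(x_1)$ be a ball whose closure lies in the given open set. Take $d$ so small that this closure avoids $\overline{\omega_3}$ for both solutions. For $x\in B_{2r}(x_1)$, the difference $W(x,t)=u(x,t)-\tilde u(x,t)$ is holomorphic and bounded in an upper half-disc centered at $T$. It is continuous up to the diameter.

For real $t>T$, the function $|W|$ is a bounded subsolution of $z_t=\Delta z+Cz$ in $B_{2r}(x_1)$, and it vanishes at $t=T$. Therefore
\[
|W(x,T+s)|\le Ce^{-c/s}\qquad\text{for }x\in B_r(x_1)\text{ and small }s>0 .
\]
If a bounded holomorphic function in a half-disc is not identically zero, the logarithm of the modulus of its boundary values is locally integrable on the diameter. Since $1/s$ is not integrable at $0$, we conclude that $W(x,\cdot)\equiv0$ for $x\in B_r(x_1)$.

So $u=\tilde u$ in $B_r(x_1)$ for $t<T$ close to $T$. Before $T$, both solutions are positive, hence real-analytic in $x$ and in $t$. They therefore coincide wherever both are defined.
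\end{proof}

\appendix
\renewcommand*{\thesection}{\Alph{section}}

\section{Local bounds and the ODE behavior}

The first lemma is a version, for complex directions, of the local regularity criterion of Giga and Kohn \cite{GK89}.

\begin{lemm}[\textbf{Local bound}]\label{le:local}
Given $A,L,d>0$, there is $S_0>0$ with the following property. Let $|\vartheta|\le\pi/3$ and $S\le S_0$. Suppose that $v$ solves $v_s=e^{i\vartheta}(\Delta v+v^p)$ in $\R^n\times[0,S)$, and that
\[
|v|^{p-1}\le\frac A{S-s},\qquad |v(\cdot,0)|\le L\ \text{ in }B_d(x_0).
\]
Then $|v(x_0,s)|\le C_0L+1$ for all $s<S$.
\end{lemm}

\begin{proof}
Take $x_0=0$ and write $\tau=S-s$. Let $z$ solve $z_s=D\Delta z+C_0|v|^p$, with $z(0)=C_0|v(0)|$. By \eqref{eq:kernel} and Duhamel's formula, $|v|\le z$. Hence
\[
z_s\le D\Delta z+F(z,s),\qquad F(z,s)=C_0\min\{z^{p-1},A/\tau\}\,z .
\]
Fix an integer $m\ge\max\{2,4C_0A\}$, and let $\Psi=\tau^{-m}|x|^{2m+2}$. Distinguishing the cases $|x|^2\ge C\tau$ and $|x|^2\le C\tau$, we find
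\[
\Psi_s-D\Delta\Psi=\frac m\tau\Psi-D(2m+2)(2m+n)\tau^{-m}|x|^{2m}\ge\frac{m}{2\tau}\Psi-C_3 .
\]
Set $L'=C_0L+1$, $C_4=C_3+C_0(2L')^p$ and $\bar z=C_0L+C_4s+\Psi$. Assume that $C_4S\le1$. Where $\Psi\le L'$, we have $F(\bar z,s)\le C_0(2L')^p$. Elsewhere, $F(\bar z,s)\le2C_0A\Psi/\tau$. So $\bar z$ is a supersolution.

At $s=0$, we have $z\le\bar z$ in $B_d$. Outside $B_d$, we have $z\le C_0(A/S)^{1/(p-1)}\le S^{-m}d^{2m+2}\le\bar z$ if $S$ is small. By comparison, $|v(0,s)|\le\bar z(0,s)\le C_0L+1$.
\end{proof}

\begin{proof}[\textbf{Proof of \eqref{eq:ode}}]
We follow Merle and Zaag \cite{MZ98}. Their Liouville theorem states that, for $1<p$ and $(n-2)p<n+2$, a nonnegative solution in $\R^n\times(-\infty,0)$ which is bounded by $C(-t)^{-1/(p-1)}$ does not depend on $x$. Let $x_k\in\Omega$ and $\tau_k\to0$. By \eqref{eq:typeI}, a subsequence of
\begin{equation}\label{eq:resc}
u_k(x,t)=\tau_k^{\frac1{p-1}}u(x_k+\sqrt{\tau_k}\,x,\,T+\tau_kt)
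\end{equation}
therefore converges in $C^{2,1}_{\rm loc}(\R^n\times(-\infty,0))$ to a nondecreasing function of $t$ alone. We combine this fact with Lemma \ref{le:local}, taken with $L=d=1$ and $S=S_0$ and then rescaled. We obtain $\theta>0$ and $t^*\in(T/2,T)$ such that, for $s\in[t^*,T)$,
\begin{equation}\label{eq:thr}
\begin{gathered}
(T-s)^{\frac1{p-1}}u(x_0,s)\le\theta\quad\text{implies}\\
u\le C(T-s)^{-\frac1{p-1}}\ \text{ in }B_{\sqrt{T-s}}(x_0)\times[s,T).
\end{gathered}
\end{equation}

Suppose that $|\Delta u|\ge\frac14u^p+k$ at points $(x_k,t_k)$ with $t_k\ge T/2$. Then $t_k\to T$. Let $s_k$ be the largest $s\in[t^*,t_k]$ such that $(T-s)^{1/(p-1)}u(x_k,s)\ge\theta$, and let $s_k=t^*$ if there is none. Define $u_k$ by \eqref{eq:resc} with $\tau_k=T-s_k$, and put $t_k'=(t_k-T)/\tau_k\in[-1,0)$.

If $s_k<t_k$, then \eqref{eq:thr} applies at $s=s_k$. Using also \eqref{eq:typeI}, we see that in all cases $u_k$ is bounded in $B_1\times[-2,t_k']$. So $u_k$ satisfies uniform Schauder estimates in $B_{1/2}\times[-3/2,t_k']$.

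If $\tau_k$ stays away from zero along a subsequence, then $\Delta u(x_k,t_k)$ is bounded along it, which is a contradiction. If $\tau_k\to0$, then $u_k(0,-1)\ge\theta$. The convergence to a nondecreasing function of $t$ then gives $\Delta u_k(0,t_k')\to0$ and $\liminf u_k(0,t_k')\ge\theta$ along a subsequence. This contradicts $|\Delta u_k(0,t_k')|\ge\frac14u_k(0,t_k')^p$.
\end{proof}

\section{Holomorphic functions in a half-disc}

The following facts are classical. We need them with uniform constants.

\begin{lemm}\label{le:pick}
Let $G$ be holomorphic in $D^+$, with $|G|\le A/\im t$.\\
$(i)$ If $\psi\in C_c^\infty(\R)$, $h>0$ and $t_0+h(\operatorname{supp}\psi+i[0,1])\subset D^+$, then
\[
\Big|\int\psi(s)G(t_0+hs)\,ds\Big|\le\frac Ah\big(\|\psi\|_{L^1}+\|\psi'\|_{L^1}+\|\psi''\|_{L^1}\big).
\]
$(ii)$ Assume moreover that $\im G\ge0$, and that $G$ extends continuously to $(T-4\rho,T)$ with real values. Then $\frac1\pi\im G(\xi+i\eta)\,d\xi$ converges weakly to a measure as $\eta\downarrow0$. If $\mu$ is the restriction of this measure to $[T,T+3\rho]$, then
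\[
H(t)=G(t)-\int\frac{d\mu(\xi)}{\xi-t}
\]
extends holomorphically to $|t-T|<3\rho$. The mass of $\mu$ and $\sup_{|t-T|\le2\rho}|H|$ are bounded in terms of $A$ and $\rho$.\\
$(iii)$ Let $t_0\in\R$. If $H$ is holomorphic near the disc $|t-t_0|\le r$ and $|H|\le A/|\im t|$ on its boundary, then $|H(t)|\le2rA/(r^2-|t-t_0|^2)$ inside.
\end{lemm}

\begin{proof}
$(i)$ The function $\tilde G(\zeta)=hG(t_0+h\zeta)$ satisfies $|\tilde G|\le A/\im\zeta$. By Taylor's formula,
\[
\tilde G(s)=\tilde G(s+i)-i\tilde G'(s+i)-\int_0^1\upsilon\,\tilde G''(s+i\upsilon)\,d\upsilon .
\]
We multiply by $\psi$ and integrate by parts in $s$.

$(iii)$ On the circle, $|(t-t_0)^2-r^2|=2r|\im t|$. We apply the maximum principle to $((t-t_0)^2-r^2)H(t)$.

$(ii)$ The formula in $(i)$ shows that $G(\cdot+i\eta)$ converges in the sense of distributions, with bounds depending only on $A$ and $\rho$. The limit of $\im G$ is nonnegative, so it is a measure, and it vanishes to the left of $T$. On $(T-3\rho,T+3\rho)$, the distributional boundary value of $\im H$ is zero. Hence $H$ extends by reflection. Since $|H|\le C/|\im t|$, the bound on $H$ follows from $(iii)$ with $r=5\rho/2$.
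\end{proof}

\begin{thebibliography}{99}
\bibitem{BC} P. Baras, L. Cohen, Complete blow-up after $T_{\max}$ for the solution of a semilinear heat equation, J. Funct. Anal. 71 (1987), 142--174.
\bibitem{COS} C.-H. Cho, H. Okamoto, M. Sh\=oji, A blow-up problem for a nonlinear heat equation in the complex plane of time, Japan J. Ind. Appl. Math. 33 (2016), 145--166.
\bibitem{ESS} L. Escauriaza, G. Seregin, V. \v Sver\'ak, Backward uniqueness for parabolic equations, Arch. Ration. Mech. Anal. 169 (2003), 147--157.
\bibitem{FKW} M. Fasondini, J. R. King, J. A. C. Weideman, Blow up in a periodic semilinear heat equation, Physica D 446 (2023), 133660.
\bibitem{FS} B. Fiedler, H. Stuke, Real eternal PDE solutions are not complex entire: a quadratic parabolic example, preprint (2024).
\bibitem{FII} Y. Fujishima, R. Ichiya, N. Ioku, Nondegeneracy and asymptotic behavior of type I blow-up for semilinear heat equations with general nonlinearities, arXiv:2610.19332.
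\bibitem{GV} V. A. Galaktionov, J. L. V\'azquez, Continuation of blowup solutions of nonlinear heat equations in several space dimensions, Comm. Pure Appl. Math. 50 (1997), 1--67.
\bibitem{GK87} Y. Giga, R. V. Kohn, Characterizing blowup using similarity variables, Indiana Univ. Math. J. 36 (1987), 1--40.
\bibitem{GK89} Y. Giga, R. V. Kohn, Nondegeneracy of blowup for semilinear heat equations, Comm. Pure Appl. Math. 42 (1989), 845--884.
\bibitem{GMS} Y. Giga, S. Matsui, S. Sasayama, Blow up rate for semilinear heat equations with subcritical nonlinearity, Indiana Univ. Math. J. 53 (2004), 483--514.
\bibitem{GNSY} J.-S. Guo, H. Ninomiya, M. Shimojo, E. Yanagida, Convergence and blow-up of solutions for a complex-valued heat equation with a quadratic nonlinearity, Trans. Amer. Math. Soc. 365 (2013), 2447--2467.
\bibitem{He} D. Henry, Geometric Theory of Semilinear Parabolic Equations, Lecture Notes in Math. 840, Springer, 1981.
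\bibitem{Ma} K. Masuda, Analytic solutions of some nonlinear diffusion equations, Math. Z. 187 (1984), 61--73.
\bibitem{MZ98} F. Merle, H. Zaag, Optimal estimates for blowup rate and behavior for nonlinear heat equations, Comm. Pure Appl. Math. 51 (1998), 139--196.
\bibitem{MZ22} F. Merle, H. Zaag, On degenerate blow-up profiles for the subcritical semilinear heat equation, arXiv:2205.06795.
\bibitem{MTZ} H. Miura, J. Takahashi, E. Zhanpeisov, Blow-up rate for the subcritical semilinear heat equation in non-convex domains, arXiv:2510.17229.
\bibitem{Mo} J. Moser, A Harnack inequality for parabolic differential equations, Comm. Pure Appl. Math. 17 (1964), 101--134.
\bibitem{N} V. T. Nguyen, On the blow-up results for a class of strongly perturbed semilinear heat equations, Discrete Contin. Dyn. Syst. 35 (2015), 3585--3626.
\bibitem{St} H. Stuke, Complex time blow-up of the nonlinear heat equation, preprint (2018).
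\bibitem{TLJO} A. Takayasu, J.-P. Lessard, J. Jaquette, H. Okamoto, Rigorous numerics for nonlinear heat equations in the complex plane of time, Numer. Math. 151 (2022), 693--750.
\bibitem{V93a} J. J. L. Vel\'azquez, Classification of singularities for blowing up solutions in higher dimensions, Trans. Amer. Math. Soc. 338 (1993), 441--464.
\bibitem{V93b} J. J. L. Vel\'azquez, Estimates on the $(n-1)$-dimensional Hausdorff measure of the blow-up set for a semilinear heat equation, Indiana Univ. Math. J. 42 (1993), 445--476.
\bibitem{We} H. F. Weinberger, Invariant sets for weakly coupled parabolic and elliptic systems, Rend. Mat. (6) 8 (1975), 295--310.
\end{thebibliography}

\end{document}
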